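\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{T}{Theorem}
\newtheorem{Le}{Lemma}
\newcommand{\re}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tth}{\tilde\theta}
\newcommand{\tX}{\tilde X}
\newcommand{\sep}{\operatorname{sep}}

\title{On the Lagrange and Markov Dynamical Spectra of a Given Horseshoe: Stable Intersections without Perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give an explicit criterion for the stable and unstable Cantor sets of a surface horseshoe of Hausdorff dimension greater than $1$ to have stable intersections. Its main hypothesis is that the two invariant bundles are not smooth. The diffeomorphism is not perturbed and no thickness is required. The criterion holds for every real H\'enon horseshoe of dimension greater than $1$ whose Jacobian is not $\pm1$. For all these horseshoes, the Lagrange and Markov dynamical spectra have non-empty interior for an open and dense set of $C^1$ functions.
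\end{abstract}

\section{Introduction}

Several problems in dynamics and in Diophantine approximation reduce to finding an interval in the sum of two regular Cantor sets. The oldest concerns the classical Lagrange and Markov spectra (cf.\ \cite{CF}). Hall showed in this way that they contain a half-line, Freiman found where it begins, and Yamada \cite{Y} has recently found intervals below it.

Both spectra are defined by a function on a shift space, so they have dynamical versions. Let $\varphi$ be a diffeomorphism of a surface and $\Lambda$ a horseshoe of $\varphi$. For a real function $f$ put
$$L(f,\Lambda)=\Big\{\limsup_{n\to\infty}f(\varphi^n(p)):p\in\Lambda\Big\},\qquad M(f,\Lambda)=\Big\{\sup_{n\in\mathbb Z}f(\varphi^n(p)):p\in\Lambda\Big\}.$$
Let $H_\varphi$ be the set of $C^1$ functions that attain their maximum on $\Lambda$ at a single point, and whose derivative there vanishes neither on $E^s$ nor on $E^u$. Roma\~na and Moreira \cite{MR} proved that $H_\varphi$ is open and dense. They also proved that if $HD(\Lambda)>1$ then, after a small perturbation of $\varphi$, both spectra have interior for an open and dense set of $f$.

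Their perturbation comes from the work of Moreira and Yoccoz on Palis' conjecture \cite{MY,MY1}. Let $K^u$, $K^s$ be the Cantor sets of $\Lambda$. The pair $(K^u,K^s)$ belongs to the class $V$ if any two of their limit geometries, at any relative scale, intersect stably after some translation (see section \ref{conf}). This is the property which yields intervals in $K^u-K^s$, and persistent tangencies with positive density in homoclinic bifurcations. Moreira and Yoccoz showed that it holds for an open and dense set of horseshoes with $HD(\Lambda)>1$. They use random perturbations, so their proof does not decide whether a given horseshoe has the property.

For given Cantor sets, stable intersections have been obtained from thickness conditions \cite{N,M}, or by exhibiting a recurrent set in particular examples. Under non-linearity or non-resonance assumptions the sum has the expected dimension (cf.\ \cite{HS}). Algom, Rodriguez Hertz and Wang \cite{ARW} have shown that it has positive measure, for non-linear $C^2$ sets with dimensions adding to more than $1$. These last results give neither intervals nor stability. Moreover, the Cantor sets of a horseshoe are in general only $C^{1+\alpha}$.

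Here the lack of smoothness takes the place of the perturbation. We say that $E^s$ is \emph{smooth along} a local unstable manifold $W$ if $E^s|_{W\cap\Lambda}$ extends to a $C^\infty$ line field along $W$, and similarly for $E^u$. We write $\lambda_s(p)$, $\lambda_u(p)$ for the multipliers of a periodic point $p$.

\medskip
\noindent{\bf Main Theorem.} \emph{Let $\Lambda$ be a horseshoe of a $C^\infty$ surface diffeomorphism $\varphi$, with $HD(\Lambda)>1$. Assume that:
\begin{itemize}
\item[(H1)] the ratio $-\log|\lambda_s(p)|/\log|\lambda_u(p)|$ is not a constant of the form $k$ or $1/k$, $k\in\mathbb N$, on the periodic points of $\Lambda$;
\item[(H2)] $E^s$ is not smooth along some local unstable manifold, and $E^u$ is not smooth along some local stable manifold;
\item[(H3)] the numbers $|\lambda_s(p)|,|\lambda_u(p)|$ are not all integer powers of a single number.
\end{itemize}
Then $(K^u,K^s)\in V$. Moreover, for every $f\in H_\varphi$,
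$$int\,L(f,\Lambda)\neq\emptyset\quad\text{and}\quad int\,M(f,\Lambda)\neq\emptyset .$$}

\noindent{\bf Remark.} Horseshoes are compact, locally maximal, topologically mixing, totally disconnected hyperbolic sets of saddle type. Condition (H2) amounts to the non-vanishing of two finite divided differences (Lemma \ref{poly}). Condition (H1) excludes area-preserving maps, and we prove nothing here about them or about the classical spectra.

\medskip
The hypotheses can be verified throughout a classical family. By a \emph{real H\'enon map} we mean a composition of maps $(x,y)\mapsto(p_i(x)-b_iy,x)$, with real coefficients, $\deg p_i\ge2$ and $b_i\ne0$.

\begin{T}\label{henon}
Let $\varphi$ be a real H\'enon map with Jacobian $b\neq\pm1$. Suppose that the points of $\mathbb C^2$ with bounded orbit form a horseshoe $\Lambda\subset\re^2$. Then (H1), (H2) and (H3) hold. Hence the conclusions of the Main Theorem hold whenever $HD(\Lambda)>1$.
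\end{T}

\noindent{\bf Example.} Condition (H2) cannot be dropped. Take the linear horseshoe whose Cantor sets $K,K'$ consist of the numbers in $[0,1]$ with digits $0,1$ in base $3$ and in base $4$. It has dimension greater than $1$ and satisfies (H1) and (H3). For $s=4^j/3^i$ we have $K+sK'\subset3^{-i}(\mathbb Z+[0,5/6])$. These $s$ are dense in $\re_+$ even for $i$ large, and $K'$ is symmetric, so no intersection is stable. Such resonances also underlie \cite{NPS}.

\medskip
The proof zooms in along a line on the product of the two Cantor sets, and counts the small rectangles near the line with suitable weights. If the count has grown fast enough for a long time, the positions of the line relative to these rectangles are described by a limit measure. We show that this measure has a smooth density transversally to the line (Theorem \ref{rigid}). This forces the count to keep growing, and it produces a recurrent compact set.

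The proof of Theorem \ref{rigid} adapts Ratner's shearing argument \cite{R}, in the form it takes in Lindenstrauss' low entropy method \cite{Li}; compare also \cite{BQ}. The templates of section \ref{templ} are those of Tsujii and Zhang \cite{TZ}. They have been used for measure rigidity in \cite{EPZ} and for surface diffeomorphisms in \cite{Lec}.

\section{Preliminaries}

\subsection{Relative configurations}\label{conf}

Fix a Markov partition by small disjoint rectangles, with alphabet $\mathbb A$. Let $\Sigma^-$ be the set of admissible pasts $\theta=(\dots,\theta_{-1},\theta_0)$. Each rectangle has smooth coordinates $(\xi,\eta)\in I^2$, $I=[0,1]$, and meets $\Lambda$ only in its interior. The local unstable manifold $W_\theta$ is a graph $\eta=\gamma_\theta(\xi)$ over $I$, and $\varphi^{-1}$ maps $W_{\theta a}$ into the interior of $W_\theta$.

We use the usual linearizing coordinates $x=\ell_\theta(\xi)\in I$ on $W_\theta$. They are $C^\infty$ and depend continuously on $\theta$. In them, the inverse branch $W_{\theta w}\to W_\theta$ of a word $w$ is an affine contraction $h_{\theta,w}$. Its derivative is $1/\lambda(\theta,w)$, and $\lambda(\cdot,a)$ is H\"older. Let $K^\Lambda_\theta\subset I$ be the image of $W_\theta\cap\Lambda$. \emph{The corresponding objects for $\varphi^{-1}$ carry a prime; a prime never denotes a derivative.}

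Up to affine maps, $K^\Lambda_\theta$ and $K'^\Lambda_{\theta'}$ are the limit geometries of $K^u$ and $K^s$. A \emph{relative configuration} $(\theta,\theta',s,t)$, $s\ne0$, is the pair of sets $t+sK^\Lambda_\theta$ and $K'^\Lambda_{\theta'}$. We call $(\theta,\theta',s)$ its \emph{base}. Its \emph{descendant} by words $w,w'$ has pasts $\theta w,\theta'w'$ and affine map $(h'_{\theta',w'})^{-1}\circ(t+s\,\cdot)\circ h_{\theta,w}$. Descendants of bases are defined in the same way.

A configuration is \emph{stably intersecting} if the two sets still meet after all small $C^{1+\alpha}$ perturbations of the embeddings and of the expanding maps. The class $V$ is defined by requiring a stably intersecting configuration over every base. A non-empty compact set $\mathcal L$ of configurations is \emph{recurrent} if each of its elements has a proper descendant in $int\,\mathcal L$. We use two known results.

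\medskip
\noindent{\bf Theorem} \cite{MY}. \emph{A configuration with a descendant in a recurrent compact set is stably intersecting.}

\medskip
\noindent{\bf Theorem} \cite[Theorem 2]{MR}. \emph{Let $(K,K')\in V$ have dimensions adding to more than $1$. If both partial derivatives of a $C^1$ function $F$ are non-zero at some point of $K\times K'$, then $int\,F(K\times K')\ne\emptyset$.}

\subsection{Templates}\label{templ}

\begin{Le}\label{nf}
For a large integer $k_0$ there are $C^\infty$ vector fields $n_\theta$ along $W_\theta$, transverse to it and continuous in $\theta$, such that
$$D\varphi\; n_\theta(h_{\theta,a}x)=\mu(\theta,a)\big(n_{\theta a}(x)+g_{\theta,a}(x)\,\partial_x\big).$$
Here $\mu(\theta,a)$ does not depend on $x$, and $g_{\theta,a}$ is a polynomial of degree at most $k_0$.
\end{Le}
\begin{proof}
Start with $\partial_\eta$, which $D\varphi$ multiplies by a smooth function $\rho$ modulo $\partial_x$. Multiplying the field by $\prod_{i\geq0}\rho(\varphi^{-i}x)/\rho(\varphi^{-i}0)$ makes this factor independent of $x$. Adding $v_\theta\partial_x$ then replaces $g$ by $g+(\lambda/\mu)v_\theta\circ h-v_{\theta a}$. So we have to solve
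$$v^{(k_0+1)}_{\theta a}=g^{(k_0+1)}+\lambda^{-k_0}\mu^{-1}\,v_\theta^{(k_0+1)}\circ h .$$
The series given by iteration converges in $C^\infty$ as soon as $|\lambda(\theta,w)|^{-k_0}/|\mu(\theta,w)|$ decays exponentially with the length of $w$.
\end{proof}

The \emph{template} $T_\theta\colon K^\Lambda_\theta\to\re$ is defined by $E^s=\re\,(n_\theta+T_\theta\partial_x)$. Invariance of $E^s$ gives
\begin{equation}\label{eqT}
T_\theta\circ h_{\theta,a}=\frac{\mu(\theta,a)}{\lambda(\theta,a)}\,(T_{\theta a}-g_{\theta,a}).
\end{equation}

\begin{Le}\label{poly}
$E^s$ is smooth along one $W_\theta$ if and only if all the templates are restrictions of polynomials of degree at most $k_0$.
\end{Le}
\begin{proof}
Suppose $T_\theta$ extends smoothly. By (\ref{eqT}), the divided differences of order $k_0+1$ of $T_{\theta w}$ are $O(|\lambda|^{-k_0}/|\mu|)$, which tends to $0$. Every past is a limit of pasts $\theta w$ with $w$ long, so these divided differences vanish for every past. The converse is clear.
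\end{proof}

\section{A Pair of Pinched Sub-Horseshoes}

\subsection{Choice of the sub-horseshoes}

Fix a letter of $\mathbb A$. A \emph{loop} is a word that can follow this letter and ends with it. If $A$ is a set of loops of the same length, we treat its elements as letters. We write $K_\theta\subset K^\Lambda_\theta$ for the set of points with future in $A^{\mathbb N}$.

\begin{Le}\label{sub}
There are such sets $A$ for $\varphi$ and $A'$ for $\varphi^{-1}$ with the following properties.
\begin{itemize}
\item[(a)] $d:=HD(K_\theta)+HD(K'_{\theta'})>1$.
\item[(b)] For $a\in A$ we have $\lambda=\lambda(\theta,a)>e$ and $\lambda^{-\alpha_+}\le|\mu(\theta,a)|\le\lambda^{-\alpha_-}$, and likewise for $A'$. The intervals $[\alpha_-,\alpha_+]\subset(r-1,r)$ and $[\alpha'_-,\alpha'_+]\subset(r'-1,r')$ are disjoint, with $r,r'\in\mathbb N$.
\item[(c)] No $T_\theta|_{K_\theta}$ and no $T'_{\theta'}|_{K'_{\theta'}}$ is a polynomial of degree at most $k_0$.
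\end{itemize}
\end{Le}
\begin{proof}
Take the words of length $n$ that are typical for the invariant measure of maximal unstable dimension. Follow each by a run of length $\epsilon n$ along a periodic orbit, and complete it to a loop with boundedly many letters. For $\epsilon$ small and $n$ large, the dimension is close to $HD(K^u)$, and $-\log|\mu|/\log|\lambda|$ is close to a number $\alpha(\epsilon)$. The same construction for $\varphi^{-1}$ gives $\alpha'(\epsilon')$.

If the ratio in (H1) is not constant, we can choose the periodic orbits so that $\alpha(\epsilon)$ and $\alpha'(\epsilon')$ are not constant. If it is constant, then $\alpha'=1/\alpha$ and (H1) applies. In both cases we can make $\alpha,\alpha'$ distinct and not integers.

By (H2) and Lemma \ref{poly}, some template has a non-zero divided difference at $k_0+2$ points. By continuity, this holds whenever the past ends with a certain word $v$ and the futures begin with certain words $v_0,\dots,v_{k_0+1}$. Add $k_0+2$ loops that begin with one common word as above, and continue with $vv_i$. This gives (c) by (\ref{eqT}), and does not affect the estimates for $n$ large. Finally, to make $\lambda$ positive, pass to the concatenations of two loops for which $\lambda$ has the same sign.
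\end{proof}

Put $\beta=d-1>0$ and $k=\max(r,r')$, and let $\lambda_{\max}$ bound $\lambda$ and $\lambda'$ on letters. Until section \ref{stable}, words are formed from $A$ and $A'$, and pasts are infinite such words unless stated otherwise. The constants $C,c$ and the symbols $O(\cdot)$, $\asymp$ depend only on $\varphi$, $A$ and $A'$.

\subsection{Jets of the templates}

Since $\alpha_+<r$, the second step in the proof of Lemma \ref{nf} applies to $A$ with $r$ in place of $k_0$. It changes the templates by polynomials of degree at most $k_0$. So we may assume $\deg g_{\theta,a}\le r$ for $a\in A$. For $x\in K_\theta$ with future $a_1a_2\dots$, put $w_n=a_1\dots a_n$ and
$$J_x=J^\theta_x=-\sum_{n\ge1}\frac{\mu(\theta,w_n)}{\lambda(\theta,w_n)}\;g_{\theta w_{n-1},a_n}\circ h_{\theta,w_n}^{-1}.$$
The $n$-th term is $O(\lambda(\theta,w_n)^{r-1-\alpha_-})$ on $I$. Thus $J_x$ is a polynomial of degree at most $r$, continuous in $\theta$ and the future, and $J_x(x)=T_\theta(x)$ by (\ref{eqT}). With $h=h_{\theta,w}$ we have
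\begin{equation}\label{eqJ}
(J^\theta_{hx}-J^\theta_{h\tilde x})\circ h=\frac{\mu(\theta,w)}{\lambda(\theta,w)}\,(J^{\theta w}_x-J^{\theta w}_{\tilde x}).
\end{equation}
Applying this to the longest common beginning of two futures gives
\begin{equation}\label{whit}
T_\theta(\tilde x)=J_x(\tilde x)+O(|x-\tilde x|^{1+\alpha_-}),\qquad x,\tilde x\in K_\theta .
\end{equation}

Let $\mm$ be the product of the Hausdorff measures of $K_\theta$ and $K'_{\theta'}$, each in its own dimension. It is Ahlfors regular of dimension $d$. For $z=(x,y)$ and $\tilde z=(\tilde x,\tilde y)$ in $K_\theta\times K'_{\theta'}$ put
$$\sep(z,\tilde z)=\min\Big(\sup_I|J_x-J_{\tilde x}|,\ \sup_I|J'_y-J'_{\tilde y}|\Big).$$
For two points of a \emph{rectangle} $h_{\theta,w}K_{\theta w}\times h'_{\theta',w'}K'_{\theta'w'}$, their \emph{separation in that rectangle} is $\sep$ of their preimages in $K_{\theta w}\times K'_{\theta'w'}$.

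\begin{Le}\label{null}
$\sep>0$ almost everywhere for $\mm\times\mm$.
\end{Le}
\begin{proof}
By Lemma \ref{sub}(c), $x\mapsto J^\theta_x$ is not constant, for any $\theta$. By compactness there is $n$ such that, for every $\theta$, it takes disjoint sets of values on two cylinders of generation $n$. By (\ref{eqJ}), a level set therefore misses, inside every cylinder, a subcylinder $n$ generations deeper. So it has measure zero. The same holds for $J'$.
\end{proof}

\begin{Le}\label{norel}
Let $E\subset K_\theta\times K'_{\theta'}$ lie on a line $y=y(x)$ of non-zero slope, and let $\kappa>0$. Suppose that there are arbitrarily small rectangles, with bounded ratio of sides, each containing two non-isolated points of $E$ whose separation in it is at least $\kappa$. Suppose that
$$a(x)T_\theta(x)+b(y)T'_{\theta'}(y)+S(x)=0\quad\text{on }E,$$
where $a,b,S$ are $C^{k+1}$, and each of $a,b$ vanishes either everywhere or nowhere. Then $a=b=0$.
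\end{Le}
\begin{proof}
By symmetry assume $\alpha_+<\alpha'_-$. Suppose $a\ne0$, and let $\varpi=\min(1+\alpha'_-,r+1)$, so that $\varpi>1+\alpha_+$. For $z=(x,y)\in E$ let $S_z=-\big(S+(bJ'_y)\circ y(\cdot)\big)/a$, and let $\hat S_z$ be its Taylor polynomial of degree $r$ at $x$. By (\ref{whit}) for $T'$,
$$T_\theta(\tilde x)=\hat S_z(\tilde x)+O(|\tilde x-x|^\varpi)\qquad\text{for }(\tilde x,\tilde y)\in E.$$
Compare this with (\ref{whit}). Since $r<1+\alpha_-$, we get $\hat S_z=J_x$ whenever $z$ is not isolated.

Now take $z,\tilde z$ in one of the given rectangles, with words $w,w'$, and put $\lambda=\lambda(\theta,w)$. By (\ref{eqJ}), the polynomial $J'_y-J'_{\tilde y}$ is $O(\lambda^{-1-\alpha'_-})$ within distance $O(1/\lambda)$ of $y$. Hence, on $h_{\theta,w}(I)$,
$$J_x-J_{\tilde x}=S_z-S_{\tilde z}+O(\lambda^{-r-1})=O(\lambda^{-\varpi}).$$
The constants here may depend on $a,b,S$ and the line. But by (\ref{eqJ}) and the separation, the supremum of the left side is at least $\kappa\lambda^{-1-\alpha_+}$. This is absurd for large $\lambda$, so $a=0$. Only one template now remains, and the same argument for $T'$, with $\varpi=r'+1$, gives $b=0$.
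\end{proof}

\subsection{Nearby leaves}

For two pasts put $\Delta=\gamma_{\tth}-\gamma_\theta$, viewed as a function of $x=\ell_\theta(\xi)$, and $\delta=\delta(\theta,\tth)=\sup|\Delta|$. Let $G=G_{\theta,\tth}=\ell_{\tth}\circ\ell_\theta^{-1}$. Let $H\colon K_\theta\to K_{\tth}$ be the stable holonomy, which preserves futures. It is bi-Lipschitz, with constant tending to $1$ as $\delta\to0$. Write $n_\theta=u_\theta\partial_\eta+v_\theta\partial_x$.

\begin{Le}\label{near}
\begin{itemize}
\item[(a)] $|\Delta|\asymp\delta\asymp|\mu(\cdot,w)|$, where $w$ is the longest common ending of $\theta,\tth$. Also $\|\Delta\|_{C^j}\le C_j\delta$ for all $j$.
\item[(b)] $G_{\theta a,\tth a}=h_{\tth,a}^{-1}\circ G_{\theta,\tth}\circ(h_{\theta,a}+e)$, with $\|e\|_{C^j}\le C_j\delta(\theta,\tth)$.
\item[(c)] $G$ is within $O(\delta)$ of a polynomial of degree at most $k$, in the $C^{k+2}$ norm.
\item[(d)] $H=G+\Delta\,(v_\theta+T_\theta)/u_\theta+o(\delta)$, uniformly as $\delta\to0$.
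\end{itemize}
\end{Le}
\begin{proof}
If the last letters differ, then $|\Delta|\asymp1$. Appending a common letter composes $\Delta$ with an inverse branch and multiplies it by a function that is bounded in every $C^j$. Up to a factor $1+O(\delta)$, this function is the transverse derivative of the dynamics. Iteration and bounded distortion give (a). By (a), the inverse branches on the two leaves, written in the coordinate $\xi$, differ by $O(\delta)$ in every $C^j$. This is (b).

The maps $G$ are bounded in every $C^j$, so (b) gives
$$\|\partial^jG_{\theta a,\tth a}\|_\infty\le\lambda(\tth,a)\lambda(\theta,a)^{-j}\|\partial^jG_{\theta,\tth}\|_\infty+C_j\delta(\theta,\tth).$$
For $j\geq k+1$ we have $j-1>\alpha_+$. Iterating along $w$ and using (a), we get $\partial^jG=O(\delta)$, which proves (c).

The stable leaf through $x$ is tangent to $\partial_\eta+\zeta\partial_x$, where $\zeta=(v_\theta+T_\theta)/u_\theta$. It reaches $W_{\tth}$ at the point whose $\xi$-coordinate is $\ell_\theta^{-1}(x+\Delta\zeta+O(\delta^2))$. Since $\partial_xG\to1$, this proves (d).
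\end{proof}

\section{Weighted Zooms along a Line}

\subsection{The space of zooms}

Let $\X_1$ be the space of triples $(\theta,x,\sigma)$, with $x\in K_\theta$ and $\sigma\in\re$, modulo
$$(\theta,h_{\theta,a}x,\sigma)\sim(\theta a,x,\sigma-\log\lambda(\theta,a)).$$
This is the suspension of the shift on $A^{\mathbb Z}$ with roof $\log\lambda$, and we give it the usual metric. Define $\X_2$ from $A'$ in the same way, and put $\X=\X_1\times\X_2$. The flow $\Phi^\tau$ adds $\tau$ to $\sigma$ and $\sigma'$. It acts on $\X\times\re$ by $\Phi^\tau(\omega,t)=(\Phi^\tau\omega,e^\tau t)$.

A \emph{frame} is $b=(\theta,\theta',\sigma,\sigma')$, and $E_b=e^\sigma K_\theta\times e^{\sigma'}K'_{\theta'}$. A point $\omega\in\X$ is represented by a frame together with a marked point of $E_b$. Translating the marked point to the origin gives a \emph{rectangle of $\omega$}. Let $E(\omega)\subset\re^2$ be the union of these rectangles, with its measure $\mm$. Let $Q_\tau(\omega)$ be the largest rectangle of $\omega$ with $\sigma,\sigma'\le\tau$.

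For $z\in E(\omega)$, moving the marked point to $z$ gives a point $\omega+z\in\X$. Put $\pi(x,y)=x-y$ and, for $X=(\omega,t)$,
$$X+z=(\omega+z,\ t+\pi z).$$
Thus $X$ describes a Cantor set together with the line $t+\pi z=0$. The points $\Phi^{-\tau}\omega$ and $\Phi^{-\tau}(\omega+z)$ approach each other exponentially as $\tau\to\infty$.

A pair $(b,t)$ represents the relative configuration $(\theta,\theta',e^{\sigma-\sigma'},e^{-\sigma'}t)$. Negative slopes are treated in the same way after replacing $y$ by $1-y$.

To obtain open sets of configurations of $\Lambda$, we also allow the pasts of a frame to be elements of $\Sigma^-$ followed by finitely many loops. This amounts to suspending a larger subshift, over $\mathbb A\sqcup A$, in which no letter of $\mathbb A$ follows a letter of $A$. We get a compact space $\hat\X\supset\X$. The forward orbit of every marked frame converges to $\X$.

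\subsection{The weight}

Let $m\geq1$ and $\epsilon_0,\kappa>0$. These will be fixed in section \ref{branch}. For $\omega\in\X$ define
$$\mathcal N(\omega)=e^m\,\mm\{z\in Q_0(\omega):|\pi z|\le4e^{-m}\}.$$
Define $\mathcal N^\flat(\omega)$ by the same formula, keeping only those $z$ whose separation from $0$ in $Q_0(\omega)$ is at most $2\kappa$.

Let $\mathbb G$ be the product of the suspended Gibbs measures of maximal dimension. It is $\Phi$-invariant. In the coordinates given by $Q_0$, its density is bounded above and below with respect to (Gibbs measure of the pasts)$\,\times\, d\sigma\,d\sigma'\times\mm$.

\begin{Le}\label{weight}
For every $\epsilon_0$ there is $\kappa$ such that, for every $m$, there is a Lipschitz function $U\ge0$ on $\hat\X$ with
$$U\ge\log(1+\mathcal N+\mathcal N^\flat/\epsilon_0)\ \text{ on }\X,\qquad\int U\,d\mathbb G\le C.$$
\end{Le}
\begin{proof}
This is Marstrand's computation. For $z=(x,y)$, the set of bounded $(\sigma,\sigma')$ with $|e^\sigma x-e^{\sigma'}y|\le4e^{-m}$ has measure $O(e^{-m}/|z|)$. Since $d>1$, we have $\iint|z-\tilde z|^{-1}d\mm\,d\mm\le C$. Hence $\int\mathcal N\,d\mathbb G\le C$. In the same way, by Lemma \ref{null} and dominated convergence, $\int\mathcal N^\flat d\mathbb G\le\epsilon_0$ for small $\kappa$, uniformly in $m$.

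Both functions are bounded. They are upper semicontinuous outside the closed $\mathbb G$-null set where $Q_0$ jumps. So they have Lipschitz majorants with almost the same integrals. Apply Jensen's inequality and extend to $\hat\X$.
\end{proof}

From now on $C(m)$ and $c(m)$ denote positive constants that may also depend on $m$ and $U$. The \emph{descendants of a frame} $b$ are the frames
$$\big(\theta w,\ \theta'w',\ \sigma-\log\lambda(\theta,w)+nm,\ \sigma'-\log\lambda'(\theta',w')+nm\big),\qquad n\ge0.$$
For $z\in E_b$, let $\omega_j(z)$ be the image under $\Phi^{jm}$ of $b$ marked at $z$. Put
$$Y_n(b)=\int_{E_b}\exp\Big(-\sum_{j<n}U(\omega_j(z))\Big)\,d\mm(z).$$
Call $b$ \emph{reduced} if $\sigma,\sigma'\in[-\log\lambda_{\max},0]$.

\begin{Le}\label{growth}
There is $C_1$, independent of $\epsilon_0$ and $m$, with the following property. There are a reduced frame $b_*$, whose pasts contain all finite words, and a closed set $\Omega$ of frames, such that $\Omega$ contains a neighborhood of $b_*$, is invariant under descendants, and satisfies
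$$\limsup_{n\to\infty}\ e^{C_1n}\inf\{Y_n(b):b\in\Omega\text{ reduced}\}=\infty .$$
\end{Le}
\begin{proof}
By Lemma \ref{weight}, the invariance of $\mathbb G$ and Fatou's lemma, a set of reduced frames of positive measure satisfies
$$\liminf_{n\to\infty}\frac1n\sum_{j<n}\frac1{\mm(E_b)}\int_{E_b}U(\omega_j(z))\,d\mm\le C.$$
Choose $b_*$ in this set, with pasts containing all words. By Jensen's inequality, $Y_n(b_*)\ge ce^{-(C+1)n}$ for infinitely many $n$.

Define the distance between two frames as the supremum of the usual distances between their corresponding descendants. By bounded distortion this gives the same topology, and passing to descendants does not increase it. Let $\mathcal U$ be an open ball around $b_*$, of radius $\epsilon_*$ so small that each term $U(\omega_j)$ varies by at most $1$ on it when the futures are fixed. Then $Y_n\ge ce^{-(C+2)n}$ on $\mathcal U$, for the same values of $n$.

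Let $\Omega$ be the closed $\epsilon_*/2$-neighborhood of the closure of the set of descendants of $b_*$. By Lemma \ref{steer}(a) in the Appendix, every $b\in\Omega$ has a descendant $\tilde b\in\mathcal U$. By compactness, finitely many operations suffice for all reduced $b\in\Omega$. Restricting the integral to the corresponding rectangle gives $Y_n(b)\ge c(m)Y_n(\tilde b)$ for all $n$. Take $C_1=C+3$.
\end{proof}

\subsection{Records and limit measures}

Let $\psi(t)=e^{-|t|}$. For a pair $(b,t)$ and $z\in E_b$, put $t_n(z)=e^{nm}(t+\pi z)$ and
$$Z_n(b,t)=\int_{E_b}\exp\Big(-\sum_{j<n}U(\omega_j(z))\Big)\,e^{nm}\psi(t_n(z))\,d\mm(z).$$
Let $P_n$ be the distribution of $(\omega_n(z),t_n(z))$ under the normalized integrand. We call $n$ a \emph{record} of $(b,t)$ if $e^{C_1n}Z_n\ge e^{C_1i}Z_i$ for all $i<n$.

Fix a compact neighborhood $\Omega_*\subset\Omega$ of $b_*$. A \emph{limit measure} is a weak limit of measures $P_{n_i}$ associated with pairs $(b_i,t_i)$, where $b_i\in\Omega_*$ and $n_i\to\infty$ is a record of $(b_i,t_i)$. For $X=(\omega,t)$ put $U_j(X)=U(\Phi^{-jm}\omega)$ and
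$$F_L(X)=\exp\Big(\sum_{j=1}^LU_j(X)\Big)e^{-Lm}\frac{\psi(e^{-Lm}t)}{\psi(t)},$$
$$\rho(X,z)=\frac{\psi(t+\pi z)}{\psi(t)}\exp\Big(\sum_{j\ge1}\big(U_j(X)-U_j(X+z)\big)\Big).$$
The last series converges exponentially.

\begin{Le}\label{limit}
Every such sequence $P_{n_i}$ is tight. A limit measure $P$ is a probability on $\X\times\re$ with the following properties, where $\E$ denotes its expectation.
\begin{itemize}
\item[(a)] $\E F_L\le e^{C_1L}$ for all $L\ge1$. In particular $\E e^{|t|/2}\le C(m)$.
\item[(b)] For every continuous compactly supported function $f$ of pairs $(X,z)$, $z\in E(\omega)$,
$$\E\int f(X+z,-z)\,d\mm(z)=\E\int f(X,z)\rho(X,z)\,d\mm(z).$$
\item[(c)] The frame of $Q_0(\omega)$ lies in $\Omega$ almost surely.
\end{itemize}
\end{Le}
\begin{proof}
We have $\int F_L\,dP_n=Z_{n-L}/Z_n$, which is at most $e^{C_1L}$ at a record. Also $F_1\ge e^{-m}e^{|t|/2}$. This gives tightness, and (a) follows by Fatou's lemma.

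For large $n$, the identity (b) holds for $P_n$ with the series in $\rho$ truncated at $j=n$. Indeed, the truncated $\rho$ is the ratio of the integrands of $Z_n$ at two points. The inner integrals are bounded and continuous in $X$, so the identity passes to the limit.

Finally, the frames of $Q_1(\omega_{n_i})$ lie in $\Omega$. If $\omega_{n_i}\to\omega$, their limits are frames of rectangles containing $Q_0(\omega)$. This gives (c).
\end{proof}

For a rectangle $Q$ of $\omega$, let $\nu_Q$ be the probability on $Q$ proportional to $\rho(X,z)\,d\mm(z)$, and write $\nu_\tau=\nu_{Q_\tau(\omega)}$. We identify $z$ with $X+z$. By (b), $\nu_\tau$ is the conditional measure of $P$ for the partition into the sets $X+Q_\tau(\omega)$.

\section{Invariance under Translations}

\begin{T}\label{rigid}
The parameters $\epsilon_0$ and $m$ can be chosen so that the following holds for every limit measure $P$. With probability at least $1/2$, the conditional law $P_\omega$ of $t$ given $\omega$ is proportional to $e^{c_\omega t}\psi(t)\,dt$, for some $c_\omega\in\re$.
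\end{T}

We will find two very close points $X,\tX$ whose lines drift apart by a small but definite amount at a large distance $e^\tau$. Section \ref{div} measures the drift. Section \ref{branch} shows that, for most $\tau$, the measure $\nu_\tau$ is spread out enough to detect it.

\subsection{Divergence of two lines}\label{div}

Fix $R\ge1$ and let $N$ be a large integer. Divide $\X\times[-R,R]$ into $N^{O(1)}$ \emph{classes}, as follows. In the coordinates given by $Q_0$, two points of a class share the last and the next $\lceil\log N\rceil$ letters on both sides. Their values of $\sigma,\sigma',t$ differ by at most $N^{-2}$. Below, $X$ and $\tX$ lie in the same class, and $\tau$ is large in terms of $R$.

The rectangle $Q=Q_\tau(\omega)$ is obtained from $Q_0(\omega)$ by deleting the endings of the two pasts. Suppose the pasts of $\tX$ have the same endings, and let $\tilde Q$ be the rectangle obtained by deleting them. Let $(\theta,\theta',\sigma,\sigma')$ be the frame of $Q$. The line of $X$ is $t^\circ+e^\sigma x-e^{\sigma'}y=0$ in $I^2$, and we write it as $y=y(x)$. It passes within $O(Re^{-\tau})$ of the marked point, so it meets $I^2$ in a segment of definite length. In the coordinates $\xi=\ell_\theta^{-1}(x)$, $\xi'=(\ell'_{\theta'})^{-1}(y)$ it is a graph $\xi'=f_X(\xi)$. We use tildes for the data of $\tX$ in $\tilde Q$, and define
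$$d_\tau(X,\tX)=e^\tau\Big(\sup|f_{\tX}-f_X|+\delta+\delta'\Big),\qquad \delta=\delta(\theta,\tth),\quad\delta'=\delta'(\theta',\tth').$$
The supremum is over an interval of fixed small length around the marked point of $X$. Put
$$p(x)=\tilde t^\circ+e^{\tilde\sigma}G(x)-e^{\tilde\sigma'}G'(y(x)).$$
This is the equation of the curve of $\tX$, evaluated on the curve of $X$. So $p$ is $e^\tau(f_{\tX}-f_X)$ times a function that is bounded in $C^1$ and bounded away from $0$. By Lemma \ref{near}(c), $p$ is within $O(e^\tau(\delta+\delta'))$ of a polynomial of degree at most $k$. Norms on such polynomials are equivalent, so
\begin{equation}\label{norm}
d_\tau(X,\tX)\asymp\|p\|_{C^{k+2}}+e^\tau(\delta+\delta').
\end{equation}
The same estimate shows that changing the interval in the definition changes $d_\tau$ by a bounded factor.

\begin{Le}\label{doubling}
There are $C_2,C_3$, depending only on $\varphi,A,A'$, such that for $0<\varrho\le1$ and $\tau$ large:
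\begin{itemize}
\item[(a)] if $d_\tau(X,\tX)\le\varrho$, then $d_{\tau+1}(X,\tX)$ is defined and is at most $C_2\varrho$;
\item[(b)] $\{\tX:d_\tau(X,\tX)\le C_2\varrho\}$ is a union of $C_3$ sets, on each of which $d_\tau\le\varrho$ for all pairs.
\end{itemize}
\end{Le}
\begin{proof}
Since $\delta,\delta'=O(e^{-\tau})$, the pasts share many more letters. Passing to a rectangle one generation larger changes $\delta,\delta'$ by bounded factors. By Lemma \ref{near}(b), it replaces $p$ by an extension of $p$, up to an affine change of variable and an error $O(e^\tau(\delta+\delta'))$. By (\ref{norm}), the distances computed in two rectangles a bounded number of generations apart are therefore comparable. This gives (a).

In (b), the functions $e^\tau(f_{\tX}-f_X)/\varrho$ are bounded in $C^1$, by (\ref{norm}). By Lemma \ref{near}(a), the pasts lie in boundedly many cylinders of diameter at most $c\varrho e^{-\tau}$, for any fixed $c$. So we can cut the set into boundedly many parts of diameter $c\varrho$ for the distance computed in $Q$. The comparability just proved gives (b) when $c$ is small.
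\end{proof}

Assume now that $d_\tau(X,\tX)\le C_2\varrho$ and $\tau\le N$. For $z\in Q$, let $\tilde z\in\tilde Q$ be the point with the same futures. The \emph{displacement} is
$$D(z)=(\tilde t+\pi\tilde z)-(t+\pi z).$$
By bounded distortion, $|\sigma-\tilde\sigma|+|\sigma'-\tilde\sigma'|=O(N^{-2}+e^{-c\tau})$. In particular $D=o(e^\tau)$ as $\tau\to\infty$. Let $(x,y)\in I^2$ be the coordinates of a point $z$ with $|t+\pi z|\le ce^\tau$. Replacing $y$ by $y(x)$ in the smooth part of $D$ gives
\begin{equation}\label{disp}
D(z)=p(x)+e^{\tilde\sigma}(H-G)(x)-e^{\tilde\sigma'}(H'-G')(y)+o(1)\,|t+\pi z| .
\end{equation}
So there is $C_4$ such that, for $\tau$ large in terms of $R$ and $\varrho$,
\begin{equation}\label{small}
|D(z)|\le C_4\varrho\quad\text{whenever }|t+\pi z|\le R\text{ or }|\tilde t+\pi\tilde z|\le R.
\end{equation}

For $jm\le\tau$, the points $\Phi^{-jm}(\omega+z)$ and $\Phi^{-jm}(\tilde\omega+\tilde z)$ are $O(N^{-2}+e^{-c\tau})$ apart. Hence the sums of $U$ over these $j$ differ by at most $C(m)$. The terms with $jm>\tau$ change $\rho$ by a factor at most $C(m)$. So on the set in (\ref{small}), $z\mapsto\tilde z$ carries $\nu_Q$ to a constant multiple of $\nu_{\tilde Q}$, up to a factor $C(m)$. If $\nu_{\tilde Q}$ gives mass at least $1/2$ to $\{|\tilde t+\pi\tilde z|\le R\}$, it follows that for every set $\mathcal S$,
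\begin{equation}\label{compare}
\nu_Q\{z:|t+\pi z|\le R,\ \tilde z\in\mathcal S\}\le C(m)\,\nu_{\tilde Q}(\mathcal S).
\end{equation}

\subsection{Branching}\label{branch}

The \emph{cells of order $j$} are the sets $X+Q_{jm}(\omega)$. The \emph{children} of a cell are the cells of order $j-1$ contained in it. Two children are \emph{separated} if any point of one and any point of the other have separation at least $\kappa$ in the parent. A cell is \emph{branching} if every family of its children with conditional mass greater than $1/2$ contains two separated children.

Let $j_0=\lfloor\tau/m\rfloor$. We say that $\tau$ is \emph{good} for $X$ if, with $\nu_\tau$-probability at least $1/2$, a point has the following property. For every $1\le l\le j_0$, at least half of its cells of orders $j_0,j_0-1,\dots,j_0-l+1$ are branching.

\begin{Le}\label{br}
Given $\epsilon>0$, we can choose $\epsilon_0$, and then $m$, so that the following holds for every limit measure and every large $N$. With probability at least $9/10$:
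\begin{itemize}
\item[(a)] at most $\epsilon N$ integers $\tau\le N$ are not good for $X$;
\item[(b)] $\nu_{Lm}(Q_0(\omega))\le e^{-\beta Lm/4}$, where $L=\lfloor N/2m\rfloor$.
\end{itemize}
\end{Le}
\begin{proof}
Let $W_j(X)=\int_{Q_{jm}}\rho(X,z)\,d\mm$. Then $p_j=W_{j-1}/W_j$ is the conditional mass of the child containing $X$ in its cell of order $j$. Put $I_j=-\log p_j$.

\emph{Lower bound for $I_j$.} Let $n\ge1$. For $z\in Q_{nm}$ the definitions give $F_n(X+z)\rho(X,z)\ge c(m)F_n(X)$, and $\mm(Q_{nm})\ge ce^{dnm}$. Conditioning on the cell of order $n$ in Lemma \ref{limit}(a), we get
$$\E\big[F_ne^{dnm}/W_n\big]\le C(m)e^{C_1n}.$$
Now $\log F_n\ge\sum_{j\le n}U_j-nm$ and $W_0\le C(m)$. So Jensen's inequality gives
\begin{equation}\label{low}
\sum_{j\le n}\E(I_j-\beta m-U_j)\ge-C_1n-C(m).
\end{equation}

\emph{Upper bound for $I_j$.} Let $\mathcal E_j=\{|t|\le e^{(j-1)m}\}$. Call a child of a cell of order $j$ \emph{active} if it meets $\mathcal E_j$, and let $N_j$ be the number of active children. If $X\in\mathcal E_j$, all active children lie in $\{|\pi z|\le4e^{(j-1)m}\}$. After applying $\Phi^{-jm}$, each has measure at least $ce^{-dm}$. Hence, by Lemma \ref{weight},
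\begin{equation}\label{count}
N_j\le Ce^{\beta m+U_j(X)},\qquad N_j^\flat\le C\epsilon_0\,e^{\beta m+U_j(X)}.
\end{equation}
Here $N_j^\flat$ counts the active children that are not separated from the child of $X$. For the second bound we take $m$ so large that $\sep$ oscillates by less than $\kappa$ on each pair of children.

Since $\E[1_{\mathcal E_j}/(p_jN_j)]\le1$, the first bound gives $\E[1_{\mathcal E_j}(I_j-\beta m-U_j)_+]\le C$. Also $\E e^{I_j}\le C(m)$, as a cell has at most $C(m)$ children. By the Cauchy--Schwarz inequality and Lemma \ref{limit}(a), $\sum_j\E[1_{\mathcal E_j^c}I_j]\le C(m)$. Together with (\ref{low}), this yields
$$\sum_{j\le n}\E(\beta m+U_j-I_j)_+\le(C+C_1)n+C(m).$$
Given $B>0$, call $X$ \emph{typical at order $j$} if $X\in\mathcal E_j$ and $p_j\le e^{B-\beta m-U_j}$. For large $n$, the expected proportion of atypical orders $j\le n$ is at most $\epsilon_B:=2(C+C_1)/B$. This number does not depend on $\epsilon_0$ or $m$.

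\emph{A cell is branching if its typical points have conditional mass at least $3/4$.} Take a family of children of mass greater than $1/2$. Its typical points have mass greater than $1/4$. Choose one of them, $X$, at which $U_j$ is within $1$ of its infimum over these points. Every child of the family that contains a typical point is active and has mass at most $e^{B+1-\beta m-U_j(X)}$. By (\ref{count}), those not separated from the child of $X$ have total mass at most $C\epsilon_0e^{B+1}$. We choose $\epsilon_0$ to make this less than $1/4$. Then some child of the family is separated from the child of $X$.

\emph{Conclusion.} The expected proportion of non-branching orders is thus at most $4\epsilon_B$. Apply the maximal inequality on $\mathbb Z$ to the indicator of these orders, and then Markov's inequality to $\nu_\tau$. The expected proportion of $\tau\le N$ that are not good is $O(\epsilon_B)$. So (a) fails with probability $O(\epsilon_B/\epsilon)$.

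Take also $\beta m\ge2B$. Then $p_j\le e^{-\beta m/2}$ at typical orders. Since $\nu_{Lm}(Q_0)=p_1\cdots p_L$, (b) holds if half of the orders $j\le L$ are typical. This fails with probability at most $2\epsilon_B$. It remains to choose $B$ large, before choosing $\epsilon_0$ and $m$.
\end{proof}

Let $\mathsf h(\epsilon)=-\epsilon\log\epsilon-(1-\epsilon)\log(1-\epsilon)$. We now fix $\epsilon<1/2$ with
\begin{equation}\label{eps}
\mathsf h(\epsilon)+\epsilon\log C_3<\beta/8,
\end{equation}
and then fix $\epsilon_0,\kappa,m$ by Lemmas \ref{br} and \ref{weight}.

\subsection{Proof of Theorem \ref{rigid}}

Let $\Theta(\omega,t)$ be the measure $\psi^{-1}P_\omega$ translated by $-t$, considered up to a positive factor. We topologize these classes by the weak topology on the normalized measures $\psi\Theta$. The function $\rho(X,z)$ is $\psi(t+\pi z)/\psi(t)$ times a function of $(\omega,z)$. So disintegrating Lemma \ref{limit}(b) over $(\omega,z)$ gives
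\begin{equation}\label{inv}
\Theta(X+z)=\Theta(X)\quad\text{for $P$-almost every $X$ and $\mm$-almost every }z .
\end{equation}

For $0<\varrho\le1$, let $\mathcal B$ be the set of $X$ for which $\Theta(X)$ is not preserved by any translation $D$ with $0<|D|\le C_4\varrho$. It suffices to prove that $P(\mathcal B)\le1/2$ for every $\varrho$. Indeed, these sets increase as $\varrho$ decreases. Outside their union, the stabilizer of $\Theta(X)$ is a closed subgroup of $\re$ with arbitrarily small elements, so it is $\re$. A measure that all translations preserve up to a factor is a multiple of some $e^{ct}dt$.

Suppose then that $P(\mathcal B)>1/2$, and let $\epsilon_1>0$ be small. By Lusin's theorem, choose a compact set $\mathcal K=\X_0\times[-R,R]$ such that $P(\mathcal K^c)\le\epsilon_1^2$ and $P_\omega$ is continuous on $\X_0$. Then $\Theta$ is continuous on $\mathcal K$. Choose also a compact set $\mathcal B_0\subset\mathcal B\cap\mathcal K$ with $P(\mathcal B_0)>1/2-\epsilon_1^2$.

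Consider the rectangles with $|\sigma-\sigma'|$ bounded by a constant large enough to include all the $Q$ and $\tilde Q$ of section \ref{div}. Two of them that meet and are not nested have comparable sides. So the maximal elements of any family of such rectangles have bounded overlap. Apply this inside $Q_\tau$ and let $\tau\to\infty$. We find that, outside a set of probability $O(\epsilon_1)$,
\begin{equation}\label{max}
\nu_Q(\mathcal K^c)\le\epsilon_1\quad\text{for all these rectangles $Q$ of }\omega .
\end{equation}
Let $\mathcal G_N$ be the set of points of $\mathcal B_0$ that satisfy (\ref{inv}), (\ref{max}) and both conclusions of Lemma \ref{br}. Then $P(\mathcal G_N)\ge1/4$ for large $N$. Choose integers $\tau_N\to\infty$ so slowly that $d_{\tau_N}\le\varrho$ on every class.

\medskip
\noindent\emph{Claim 1. For large $N$ there are $X,\tX\in\mathcal G_N$ in the same class, and an integer $\tau\in(\tau_N,N]$ that is good for $X$, with $\varrho<d_\tau(X,\tX)\le C_2\varrho$.}

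\smallskip
Suppose not. Divide $\mathcal G_N$ according to the class and to the set of $\tau\le N$ that are not good. This gives at most $e^{\mathsf h(\epsilon)N+o(N)}$ parts. For $\tau=\tau_N,\dots,N$ we cover each part by subsets, each lying within $d_\tau$-distance $\varrho$ of one of its own points.

On passing from $\tau$ to $\tau+1$, the distance from that point is at most $C_2\varrho$, by Lemma \ref{doubling}(a). If $\tau+1$ is good, it is still at most $\varrho$, by our assumption. Otherwise we split the subset into $C_3$ pieces, by Lemma \ref{doubling}(b). In the end $\mathcal G_N$ is covered by at most $e^{\mathsf h(\epsilon)N+o(N)}C_3^{\epsilon N}$ sets.

In each final set, the pasts of all points have the same two endings, which lead from scale $e^N$ down to scale $1$. The words leading from a cell of order $L=\lfloor N/2m\rfloor$ down to such a point are endings of these two words. So the set meets $O(N^2)$ cells of order $0$ inside each cell of order $L$. By Lemma \ref{br}(b), its probability is at most $e^{-\beta N/8+o(N)}$. Now (\ref{eps}) gives $P(\mathcal G_N)\to0$, a contradiction.

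\medskip
\noindent\emph{Claim 2. If $\epsilon_1$ is small enough, then for infinitely many $N$ the pair given by Claim 1 satisfies
$$\nu_\tau\{z:|t+\pi z|\le R,\ |D(z)|\ge\epsilon_1\varrho\}\ge\sqrt{\epsilon_1}.$$}

Suppose not. Take a sequence $\epsilon_1\to0$ for which this fails. For each term choose $N$ so large that the inequality fails and that $Re^{-\tau}$, and the last term of (\ref{disp}) on $\{|t+\pi z|\le R\}$, tend to $0$ along the sequence.

View $\nu_\tau$ as a measure on the space of futures in the frame of $Q_\tau$. Pass to a subsequence along which the pasts, the numbers $\sigma-\tau$ and $\sigma'-\tau$, the lines and the measures converge. We also ask that, for each $l$, the partition of the space of futures into cells of order $j_0-l$ be eventually constant. Let $\nu$ be the limit measure and $E\subset K_\theta\times K'_{\theta'}$ its support. By (\ref{max}), $E$ lies on the limit line.

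By (\ref{norm}) and Lemma \ref{near}(a), we may also assume that
$$p/\varrho\to S,\qquad e^{\tilde\sigma}\Delta/\varrho\to a,\qquad e^{\tilde\sigma'}\Delta'/\varrho\to b$$
in $C^{k+1}$. Each of $a,b$ vanishes either everywhere or nowhere. If both vanish, then $S$ is a polynomial, and it is non-zero because $d_\tau>\varrho$. The inequality of the claim fails, so $D/\varrho$ tends to $0$ in measure. By (\ref{disp}) and Lemma \ref{near}(d),
\begin{equation}\label{rel}
S+a\,\frac{v_\theta+T_\theta}{u_\theta}-b\,\frac{v'_{\theta'}+T'_{\theta'}}{u'_{\theta'}}=0\quad\text{on }E.
\end{equation}

For cells of positive $\nu$-mass, being branching passes to the limit. Since $\tau$ is good, a set of $\nu$-measure at least $1/2$ consists of points lying in infinitely many branching cells. None of these points is an atom, because no child of a branching cell has conditional mass greater than $1/2$.

By martingale convergence, choose such a point at which the conditional mass of the non-atomic part of $\nu$ tends to $1$. In each of its small branching cells, the children that carry non-atomic mass have total conditional mass greater than $1/2$. Two of them are therefore separated, and each contains a non-isolated point of $E$. Lemma \ref{norel} now applies to (\ref{rel}) and gives $a=b=0$. Then the non-zero polynomial $S$ vanishes on an infinite set, which is absurd. This proves Claim 2.

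\medskip
Fix $\epsilon_1$ as in Claim 2, and so small that $(1+C(m))\epsilon_1<\sqrt{\epsilon_1}$, with $C(m)$ as in (\ref{compare}). By (\ref{small}), (\ref{compare}), (\ref{inv}) and (\ref{max}), for infinitely many $N$ there is $z$ such that
$$X+z\in\mathcal K,\qquad\tX+\tilde z\in\mathcal K,\qquad\epsilon_1\varrho\le|D(z)|\le C_4\varrho,$$
$$\Theta(X+z)=\Theta(X),\qquad\Theta(\tX+\tilde z)=\Theta(\tX).$$
Let $N\to\infty$ along a subsequence. The points $X$ and $\tX$ tend to one point $X_\infty\in\mathcal B_0$. The points $X+z$ and $\tX+\tilde z$ tend to $(\omega_\infty,t_\infty)$ and $(\omega_\infty,t_\infty+D)$, with $0<|D|\le C_4\varrho$. By continuity,
$$\Theta(X_\infty)=\Theta(\omega_\infty,t_\infty)=\Theta(\omega_\infty,t_\infty+D).$$
The last term is the translate of the middle one by $-D$. This contradicts $X_\infty\in\mathcal B$. \hfill$\square$

\section{The Main Theorem}

\subsection{Records never stop}

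\begin{Le}\label{records}
There is a non-empty open set of pairs $(b,t)$, containing some $(b_*,t_*)$, all of which have infinitely many records.
\end{Le}
\begin{proof}
We have $Z_{n+l}/Z_n=\int F^+_l\,dP_n$, where
$$F_l^+(\omega,t)=\exp\Big(-\sum_{j=0}^{l-1}U(\Phi^{jm}\omega)\Big)e^{lm}\frac{\psi(e^{lm}t)}{\psi(t)}$$
is bounded and continuous. Let $P$ be a limit measure. Since $\rho(X,\cdot)$ is bounded above and below on $Q_0$,
$$\E F_l^+\ge c(m)\,\E\int_{Q_0(\omega)}F_l^+(X+z)\,d\mm(z).$$
For the $\omega$ given by Theorem \ref{rigid} we have $|c_\omega|<1/2$ almost surely, by Lemma \ref{limit}(a). So $P_\omega$ has density at least $c$ on $[-3,3]$. Integrating first in $t$ and using Lemma \ref{limit}(c), we get
$$\E F_l^+\ge c(m)\inf\{Y_l(b):b\in\Omega\text{ reduced}\}.$$
By Lemma \ref{growth}, there is one $l$ such that $\E F_l^+\ge2e^{-C_1l}$ for all limit measures.

By tightness there is therefore $n_0$ such that $e^{C_1l}Z_{n+l}>Z_n$ whenever $b\in\Omega_*$ and $n\ge n_0$ is a record. So every record $n\geq n_0$ is followed by another one.

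It remains to find one such record. We have $\int Z_n(b_*,t)\,dt=2Y_n(b_*)$. The part of this integral outside a fixed bounded interval is $O(\exp(-e^{nm}))$. By Lemma \ref{growth}, $e^{C_1n}Z_n(b_*,t)$ is unbounded as $n$ and $t$ vary. It is bounded for $n\le n_0$. So some $(b_*,t_*)$ has a record $n>n_0$ with strict inequalities. This persists in a neighborhood.
\end{proof}

\subsection{Stable intersections}\label{stable}

We return to the configurations of $\Lambda$, with arbitrary admissible words. Apply Lemma \ref{records} for both signs of the slope. We obtain configurations $c_\pm=(\theta_\pm,\theta'_\pm,s_\pm,t_\pm)$, with $s_-<0<s_+$. A past in $\Sigma^-$ close to $\theta_\pm$ ends with many loops, so it is the past of a nearby frame. Hence all configurations near $c_\pm$ have infinitely many records. Let $\mathcal L$ be the union of two small compact neighborhoods of $c_+$ and $c_-$.

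\emph{Every base has a descendant over which $int\,\mathcal L$ has a point.} By (H3) and Lemma \ref{steer}(b), its descendants accumulate on $(\theta_+,\theta'_+,s)$ for all $s$ of one sign. If this sign is positive, we are done. If it is negative, we append loops, which preserve the sign, and approach $(\theta_-,\theta'_-,s_-)$.

\emph{The set $\mathcal L$ is recurrent.} Let $c\in\mathcal L$, and take a limit measure along its records. By Theorem \ref{rigid}, its support contains $\{\omega\}\times\re$ for some $\omega$. So there is a base such that the descendants of $c$ accumulate on all configurations over it. Renormalization acts on $t$ by an affine bijection. By the previous paragraph, one of these configurations has a descendant in $int\,\mathcal L$. By continuity, so does $c$.

Over every base there is thus a configuration with a descendant in the recurrent compact set $\mathcal L$. Hence $(K^u,K^s)\in V$.

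\subsection{Proof of the Main Theorem}

It remains to treat the spectra. Let $f\in H_\varphi$ attain its maximum on $\Lambda$ at $x_M$. This point lies on the stable manifold of a periodic point and on the unstable manifold of a periodic point \cite[\S4]{MR}. So its itinerary is eventually periodic in both directions.

We first find a sub-horseshoe that avoids $x_M$ and whose Cantor sets are in $V$. The pasts $\theta_\pm,\theta'_\pm$ contain all words in $A$, respectively $A'$. So each has an ending that does not occur in the itinerary of $x_M$. Call these four words \emph{markers}, and shrink $\mathcal L$ so that its pasts end with them. Let $\Lambda_l$ be the set of points in whose itinerary every block of length $l$ contains a marker. For large $l$ it is a horseshoe, and $x_M\notin\Lambda_l$.

By compactness, the recurrence of $\mathcal L$ uses finitely many pairs of words. Finitely many pairs also suffice to bring under $int\,\mathcal L$ every base whose pasts end with markers and whose slope satisfies $|\log|s||\le C$. All these words lead from a marker to a marker, so they are allowed in $\Lambda_l$ when $l$ is large. For a suitable $C$ independent of $l$, every base of $\Lambda_l$ has a descendant of the kind just described. So the Cantor sets of $\Lambda_l$ are in $V$. Its dimension is greater than $1$ for large $l$, since it tends to $HD(\Lambda)$.

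We now follow \cite[\S4]{MR}. Choose $\epsilon'>0$ such that $f<f(x_M)-2\epsilon'$ on $\Lambda_l$, and such that $Df$ vanishes neither on $E^s$ nor on $E^u$ at the points of $\Lambda$ where $f>f(x_M)-\epsilon'$. Take a central block of the itinerary of $x_M$ so long that $f>f(x_M)-\epsilon'$ on its cylinder. For $q$ in a small rectangle of $\Lambda_l$, insert this block, with fixed connecting words, between the past and the future of $q$. This defines a point $\tilde A(q)\in\Lambda$. The map $\tilde A$ extends to a $C^1$ diffeomorphism preserving both laminations.

Outside a bounded interval of times, the orbit of $\tilde A(q)$ is close to $\Lambda_l$. So the supremum of $f$ on it is attained at one of finitely many times. On a smaller rectangle it is attained at a fixed time $i_0$. There $f\circ\varphi^{i_0}\circ\tilde A$ has non-zero stable and unstable derivatives. By the second theorem quoted in section \ref{conf}, its image contains an interval, and this interval lies in $M(f,\Lambda)$.

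Finally, concatenate longer and longer central blocks of the itinerary of $\tilde A(q)$, joining them inside $\Lambda_l$. The resulting orbit accumulates on the whole orbit of $\tilde A(q)$, and otherwise only on $\Lambda_l$. So the same interval lies in $L(f,\Lambda)$. \hfill$\square$

\section{Horseshoes of H\'enon Maps}

Let $\varphi$ be as in Theorem \ref{henon}, of degree $D\geq2$. That theorem follows from the next two lemmas.

\begin{Le}
Condition (H2) holds.
\end{Le}
\begin{proof}
Let $G^+$ be the Green function of $\varphi$ (cf.\ \cite{BS,HO}). It is continuous, satisfies $G^+\circ\varphi=DG^+$, and vanishes exactly at the points with bounded forward orbit. Elsewhere it is pluriharmonic and has no critical point.

The parametrizations of the leaves $W_\theta$ by $x$ extend holomorphically to a small complex neighborhood $\mathcal D$ of $I$, whose closure the maps $h_{\theta,a}$ send into $\mathcal D$. Start the proof of Lemma \ref{nf} with a constant transverse vector in each rectangle. Its products and series then converge on $\overline{\mathcal D}$, so $n_\theta$ is holomorphic. The points of a complex unstable leaf have bounded backward orbit. Hence $G^+$ is positive on the leaf over $\overline{\mathcal D}\setminus K^\Lambda_\theta$.

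Suppose that $E^s$ is smooth along an unstable leaf. By Lemma \ref{poly}, all templates are polynomials. So $e_\theta=n_\theta+T_\theta\partial_x$ is holomorphic on $\mathcal D$, and $D\varphi\,e_\theta(h_{\theta,a}x)=\mu\,e_{\theta a}(x)$. The function $\chi_\theta=\partial G^+(e_\theta)$ is holomorphic on $\mathcal D\setminus K^\Lambda_\theta$, and for a word $w$ of length $n$,
$$\chi_\theta\circ h_{\theta,w}=\mu(\theta,w)\,D^{-n}\,\chi_{\theta w}.$$
The functions $\chi_\theta$ are uniformly bounded on $\overline{\mathcal D}\setminus\bigcup_ah_{\theta,a}(\mathcal D)$. Therefore $\chi_\theta(x)\to0$ as $x\to K^\Lambda_\theta$. By Rad\'o's theorem $\chi_\theta$ extends holomorphically to $\mathcal D$. It vanishes on a Cantor set, so it is zero.

On a bounded gap of $K^\Lambda_\theta$, the function $G^+$ attains a positive maximum. There its derivative vanishes along $W_\theta$ and along the transverse real vector $e_\theta$. Since $G^+$ is invariant under complex conjugation, this is a critical point, a contradiction. The same argument applies to $\varphi^{-1}$.
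\end{proof}

\begin{Le}
The numbers $\log|\lambda_u(p)|$ do not lie in a discrete subgroup of $\re$. Hence (H3) and (H1) hold.
\end{Le}
\begin{proof}
The fixed points of $\varphi^n$ correspond to the solutions of a cyclic system of equations $p_i(x_i)-b_ix_{i-1}-x_{i+1}=0$. This system has no solutions at infinity. Its Jacobian is $\det(1-D\varphi^n)$, up to a sign that does not depend on the solution. All solutions lie in $\Lambda$, so they are simple. The Euler--Jacobi formula \cite[Chapter 5]{GH} gives a known sum rule (cf.\ \cite{CHRV}):
$$0=\sum_{\varphi^n(p)=p}\frac{-1}{(1-\lambda_u)(1-\lambda_s)}=\sum_{i\ge1,\,j\ge0}\ \sum_{\varphi^n(p)=p}\lambda_u^{-i}\lambda_s^{\,j}.$$
Here $\lambda_u$ and $\lambda_s=b^n/\lambda_u$ are the eigenvalues of $D\varphi^n(p)$.

Suppose the logarithms lie in a discrete subgroup $\Gamma$. Apply Liv\v sic's theorem with values in $\re/\Gamma$, and lift the transfer function, which is possible since $\Lambda$ is totally disconnected. We find that $\log\|D\varphi|_{E^u}\|$ is cohomologous to a locally constant function. The signs are locally constant as well. After recoding, $\lambda_u$ is thus a product of weights along a closed path in a finite graph.

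Each inner sum is then the trace of $B_{ij}^n$, for a matrix $B_{ij}$ of fixed size. By hyperbolicity, the spectral radius of $B_{ij}$ decays exponentially in $i+j$. So the eigenvalues $\zeta$ of all the $B_{ij}$ are absolutely summable, and $\sum\zeta^n=0$ for all $n\ge1$. The meromorphic function $\sum\zeta z/(1-\zeta z)$ therefore vanishes, and this forces every $\zeta$ to be $0$. But $B_{20}$ has positive weights on the edges of the graph, so it has a positive eigenvalue. This contradiction proves the first assertion, and (H3).

If the ratio in (H1) were constant, then $\lambda_u\lambda_s=b^n$ and $|b|\ne1$ would make $\log|\lambda_u|$ proportional to $n$. We have just excluded this.
\end{proof}

\section{Appendix}

\subsection{Returns of the relative scale}

Write $b\succ\tilde b$ if $\tilde b$ is a limit of descendants of $b$, for frames or for bases. By continuity this relation is transitive. It commutes with translations of $(\sigma,\sigma')$, and with multiplication of $s$ by a constant.

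\begin{Le}\label{steer}
\begin{itemize}
\item[(a)] Let $b_*$ be a frame whose pasts are infinite words in $A$ and $A'$. If $b_*\succ b$, then $b\succ b_*$.
\item[(b)] Assume (H3). Given a base $(\theta,\theta',s)$ of $\Lambda$ and pasts $\tth,\tth'$, we have $(\theta,\theta',s)\succ(\tth,\tth',\tilde s)$ for all $\tilde s$ of at least one sign.
\end{itemize}
\end{Le}
\begin{proof}
(a) Write $b_*=(\vartheta,v_*)$, where $\vartheta$ is the pair of pasts and $v_*\in\re^2$. The set $S=\{v:(\vartheta,0)\succ(\vartheta,v)\}$ is a closed semigroup. Starting from any frame, we can append words with longer and longer endings taken from $\vartheta$. By adjusting their lengths and $n$, we can keep $(\sigma,\sigma')$ within a bounded distance of any prescribed point. So $S$ meets every ball of some fixed radius, and $b\succ(\vartheta,v)$ for some $v$.

Let $v_0\in S$, and write $-v_0=\sum c_iv_i$ with $c_i\ge0$ and $v_i\in S$. By Dirichlet's theorem there is $q\ge1$ with every $qc_i$ as close as we wish to an integer $n_i\geq0$. Then $(q-1)v_0+\sum n_iv_i\in S$ is close to $-v_0$. So $S$ is a group. Since $b_*\succ b\succ(\vartheta,v)$, we have $v-v_*\in S$. Hence $(\vartheta,v)\succ b_*$, and so $b\succ b_*$.

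(b) For a pair of pasts $\vartheta$, let $S_\vartheta=\{s\in\re^*:(\vartheta,1)\succ(\vartheta,s)\}$. This closed semigroup has elements of modulus greater than $1$ and smaller than $1$. As in (a), it is a group. For any $\vartheta,\tilde\vartheta$, mixing gives $s_1,s_2$ with $(\vartheta,1)\succ(\tilde\vartheta,s_1)$ and $(\tilde\vartheta,1)\succ(\vartheta,s_2)$. Then $s_1s_2S_{\tilde\vartheta}\subset S_\vartheta$ and $s_1s_2\in S_\vartheta$. So the group does not depend on $\vartheta$. Taking periodic pasts shows that it contains all the multipliers. By (H3), their squares generate a dense subgroup of $\re_+$. So the group contains $\re_+$, and (b) follows.
\end{proof}

\end{document}
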